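\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[Subadjunction for Moishezon subvarieties]
{Subadjunction for Moishezon subvarieties of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\mult}{\operatorname{mult}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that a curve of geometric genus $g$ and canonical degree less than $2g-2$ on a compact K\"ahler manifold lies on a Moishezon surface. More generally, every maximal Moishezon subvariety satisfies a subadjunction formula. We also show that a curve of negative canonical degree lies on a uniruled Moishezon subvariety.
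\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

All manifolds below are complex and connected. A {\em subvariety} is an irreducible closed analytic subset, and curves and surfaces are irreducible.

A compact complex surface containing a curve of positive self-intersection is projective (see \cite[Chapter IV]{bhpv}). For a smooth curve $C$ of genus $g$ on a manifold $X$ of any dimension, the analogue of the self-intersection number is
\[
\deg N_{C/X}=2g-2-K_X\cdot C .
\]
Its positivity does not make $X$ projective, as the product of $\mathbb P^2$ and a non-algebraic torus shows. The natural question is the following.

\begin{ques}\label{ques}
Let $C$ be a curve of geometric genus $g$ on a compact K\"ahler manifold $X$. Assume that $K_X\cdot C<2g-2$. Does $C$ lie on a Moishezon surface in $X$?
\end{ques}

Oguiso and Peternell raised the problem of deducing algebraicity from an {\em ample} normal bundle (see \cite[Conjectures 4.1 and 4.2]{op}, and \cite{lin} for threefolds). Question \ref{ques} is its counterpart for the determinant, and we have not seen it stated in this form. The normal bundle may now have very negative quotients, and neither $C$ nor any multiple of it is assumed to move.

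The answer is affirmative in every dimension.

\begin{thm}\label{thm-curve}
Let $C$ be a curve on a compact K\"ahler manifold $X$. Let $g$ be the genus of its normalization $\widetilde C$, and let $\mathfrak c$ be the conductor divisor on $\widetilde C$. If no Moishezon surface in $X$ contains $C$, then
\[
2g-2+\deg\mathfrak c\leq K_X\cdot C .
\]
In particular, $2p_a(C)-2\leq K_X\cdot C$ if, moreover, $C$ is Gorenstein.
\end{thm}

We call a Moishezon subvariety of $X$ {\em maximal} if no other Moishezon subvariety contains it. Such subvarieties obey a formula of the type that Kawamata \cite{kawamata} proved for log canonical centers, although no boundary divisor is given on $X$.

\begin{thm}[Main theorem]\label{thm-main}
Let $V$ be a positive-dimensional maximal Moishezon subvariety of a compact K\"ahler manifold $X$. Then there are a resolution $\mu:\widetilde V\to V$ with $\widetilde V$ projective and an effective $\mu$-exceptional divisor $E$ such that
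\[
\mu^*K_X-K_{\widetilde V}+E
\]
is pseudo-effective.
\end{thm}

Here are two consequences.

\begin{cor}\label{cor-normal}
Let $V$ be a positive-dimensional projective submanifold of a compact K\"ahler manifold $X$. If $-\det N_{V/X}$ is not pseudo-effective, then $V$ lies in a Moishezon subvariety of larger dimension.
\end{cor}

\begin{cor}\label{cor-kappa}
Let $X$ be a compact K\"ahler manifold with $-K_X$ nef. Then every maximal Moishezon subvariety of $X$ has Kodaira dimension at most zero.
\end{cor}

The maximal Moishezon subvarieties of a complex torus are translates of abelian varieties. Corollary \ref{cor-kappa} gives an analogue for Calabi--Yau and hyperk\"ahler manifolds.

The same construction extends a theorem of Mori (see \cite{mori} and \cite{mm}) to K\"ahler manifolds.

\begin{thm}[Rational curves]\label{thm-mori}
Let $C$ be a curve on a compact K\"ahler manifold $X$ with $K_X\cdot C<0$. Then $C$ lies in a uniruled Moishezon subvariety. In particular, a rational curve passes through every point of $C$.
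\end{thm}

The existence of some rational curve on $X$ follows from the work of Cao--H\"oring \cite{ch} and Ou \cite{ou}. Our proof does not use their results, and it gives no bound on degrees.

Campana's algebraic coreduction \cite{campana} describes the maximal Moishezon subvarieties through very general points. They are fibers of an almost holomorphic map, so ordinary adjunction applies to them. The point of Theorem \ref{thm-main} is that $V$ may be rigid and singular, and $X$ may contain no divisors.

We first show that a non-Moishezon subvariety has unbounded volume with respect to K\"ahler classes that remain bounded on $V$. These classes contain currents that are very singular along $V$. We then cut down to $V$ in the manner of Angehrn--Siu \cite{as}. The intermediate centers are singular and non-algebraic. We handle them with a K\"ahler version of quasi-log structures (see \cite{ambro-ql} and \cite{fujino}), so that positivity of moduli parts is needed only on a projective variety.

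The paper is organized as follows. Section \ref{sec2} illustrates the argument on surfaces. Section \ref{sec3} records the known results that we use, and Section \ref{sec4} develops the quasi-log structures. In Section \ref{sec5}, we prove Theorems \ref{thm-curve} and \ref{thm-main} and their corollaries. Section \ref{sec6} treats rational curves. Section \ref{sec7} contains the statement on volumes, whose proof relies only on Section \ref{sec3}.

We identify line bundles and divisors with their first Chern classes when convenient. Resolutions are projective morphisms. Thus a resolution $\pi:\widetilde W\to W$ of a subvariety of a compact K\"ahler manifold has K\"ahler source, which is projective exactly when $W$ is Moishezon. A divisor on $\widetilde W$ is {\em $\pi$-exceptional} if its image has codimension at least two in $W$.

\section{Curves on K\"ahler surfaces}\label{sec2}

Let $C$ be a curve on a non-projective compact K\"ahler surface $X$. Theorem \ref{thm-volume} below gives K\"ahler classes $\omega_j$ with $\omega_j\cdot C=1$ and $\omega_j^2\to\infty$. By the Hodge index theorem,
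\[
C^2\leq \frac{(\omega_j\cdot C)^2}{\omega_j^2}\longrightarrow 0 .
\]
Hence $2p_a(C)-2\leq K_X\cdot C$, which is the classical case of Theorem \ref{thm-curve}. In higher dimension, currents take the place of the Hodge index theorem, and the argument has to be repeated on a decreasing sequence of subvarieties.

\begin{rem}
The K\"ahler assumption is necessary from dimension three on. Let $X\to\mathbb P^1$ be the twistor space of a K3 surface and let $C$ be a twistor line. Then $N_{C/X}\simeq\mathcal O(1)^{\oplus2}$, so $K_X\cdot C=-4$. A surface containing $C$ would meet every fiber in a curve. But a very general fiber contains no curves.
\end{rem}

\begin{rem}
Let $T$ be a positive-dimensional complex torus without curves and let $V$ be a projective manifold. Then $V\times\{0\}$ is a maximal Moishezon subvariety of $V\times T$ with trivial normal bundle. Thus Theorems \ref{thm-curve} and \ref{thm-main} are sharp.
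\end{rem}

\section{Preliminaries}\label{sec3}

\begin{say}[The K\"ahler cone]\label{say-dp}
Let $Z$ be a compact K\"ahler manifold of dimension $k$. We use two theorems of Demailly--P\u aun \cite{dp}.
\begin{itemize}
\item[(i)] The K\"ahler cone is a connected component of the set of $\alpha\in H^{1,1}(Z,\mathbb R)$ such that $\alpha^{\dim Z'}\cdot Z'>0$ for every positive-dimensional subvariety $Z'$.
\item[(ii)] A nef class $\alpha$ with $\alpha^k>0$ is big. That is, $\alpha-\eta$ is pseudo-effective for some K\"ahler class $\eta$.
\end{itemize}
If $Z$ has a big rational class, then $Z$ is Moishezon \cite{js}. The function $(\alpha^k)^{1/k}$ is concave on the nef cone (see \cite[Section 5]{demailly93}).
\end{say}

\begin{say}[Currents]\label{say-currents}
Let $Z$ be as above, let $\alpha$ be nef, let $x\in Z$, and let $\tau>0$ satisfy $\tau^k<\alpha^k$. Then $\alpha$ contains a closed positive current $T$ with analytic singularities and Lelong number $\nu(T,x)\geq\tau$. This is Demailly's mass concentration theorem \cite[Section 6]{demailly93} combined with regularization \cite{demailly92}. See also \cite{tosatti}.

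After a sequence of blow-ups, the pull-back of a closed positive current with analytic singularities is the sum of an effective $\mathbb R$-divisor, lying over its polar set, and a current whose class is nef.

The Lelong numbers of closed positive $(1,1)$-currents on $Z$ are uniformly bounded when their classes range over a bounded set.
\end{say}

\begin{say}[Positive classes]\label{say-positive}
Let $Y$ be a projective manifold and let $a\in H^2(Y,\mathbb R)$. Numerical and homological equivalence agree for rational one-cycles. So there is a unique $a^\flat\in N^1(Y)_{\mathbb R}$ with the same degree as $a$ on every curve. This operation commutes with pull-back. By Kleiman's criterion, it takes K\"ahler classes to ample classes.

Now let $Y$ be any compact K\"ahler manifold and let $a\in H^{1,1}(Y,\mathbb R)$. If $Y$ is not projective, we call $a$ {\em positive} when it is K\"ahler. If $Y$ is projective, we call $a$ {\em positive} when $a^\flat$ is ample. Limits of positive classes are called {\em semipositive}. In both cases the following properties hold.
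\begin{itemize}
\item[(i)] Positive classes form an open convex cone. They restrict to positive classes on submanifolds.
\item[(ii)] Let $p:Y'\to Y$ be a composition of blow-ups with smooth centers and let $a$ be positive. There is an effective $p$-exceptional divisor $G$ such that $p^*a-\delta G$ is positive for $0<\delta\ll1$.
\item[(iii)] Let $f:Y\to X$ be a morphism to a compact K\"ahler manifold. A $\mathbb Q$-line bundle $M$ on $Y$ is $f$-ample if $M+f^*b$ is positive for some $b\in H^{1,1}(X,\mathbb R)$.
\end{itemize}
\end{say}

\begin{say}[Vanishing and negativity]\label{say-vanishing}
Let $f:Y\to W$ be a projective morphism from a manifold to a complex space. Let $\Delta$ be a $\mathbb Q$-divisor with simple normal crossing support and coefficients in $[0,1)$. If $M$ is a line bundle and $M-(K_Y+\Delta)$ is $f$-ample, then $R^if_*M=0$ for $i>0$ (see \cite[Section 3]{nakayama}).

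Let $f$ be projective and bimeromorphic, with $W$ normal. If $D$ is an $\mathbb R$-divisor such that $-D$ is $f$-nef and $f_*D\geq0$, then $D\geq0$. This is the negativity lemma \cite[Lemma 3.39]{km}. We need it only for Moishezon spaces, which are algebraic \'etale locally.
\end{say}

\begin{say}[Canonical bundle formula]\label{say-cbf}
Let $h:Y\to Z$ be a surjective morphism with connected fibers between projective manifolds. Let $\Theta$ be a $\mathbb Q$-divisor with simple normal crossing support whose horizontal coefficients are less than one. For a prime divisor $Q$ on $Z$, put
\[
b_Q(\Theta)=1-\sup\{t\in\mathbb R\mid (Y,\Theta+th^*Q)\text{ is sub log canonical over }\eta_Q\},
\]
where $\eta_Q$ is the generic point of $Q$. Only finitely many of these numbers are nonzero. Assume that $h_*\mathcal O_Y(-\lfloor\Theta\rfloor)$ has rank one and that $K_Y+\Theta\sim_{\mathbb Q}h^*N$. Then
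\[
N-K_Z-\sum_Q b_Q(\Theta)Q
\]
is the push-forward of a nef $\mathbb Q$-divisor from a birational model of $Z$ (see \cite[Theorem 2]{kawamata} and \cite[Theorem 0.2]{ambro-bp}). In particular, it is pseudo-effective.
\end{say}

\section{Quasi-log structures along a subvariety}\label{sec4}

We fix a compact K\"ahler manifold $X$ and a positive-dimensional subvariety $V\subset X$. The following definition adapts that of \cite{ambro-ql} to transcendental classes.

\begin{defn}\label{def-structure}
A {\em quasi-log structure along $V$} is a collection
\[
\bigl(W,\ \omega,\ f:(Y,\Gamma)\to W\bigr).
\]
Here $W\subset X$ is a subvariety containing $V$, $\omega\in H^{1,1}(X,\mathbb R)$, $f$ is a projective surjective morphism from a compact K\"ahler manifold, and $\Gamma$ is a $\mathbb Q$-divisor with simple normal crossing support. We require:
\begin{itemize}
\item[(1)] the class $f^*(K_X+\omega)-(K_Y+\Gamma)$ is positive;
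\item[(2)] $\mult_P\Gamma<1$ for every prime divisor $P$ with $f(P)\supset V$;
\item[(3)] $f_*\mathcal O_Y(-\lfloor\Gamma\rfloor)\subset\mathcal O_W$.
\end{itemize}
Condition (3) means that every local section on the left is the pull-back of a holomorphic function on $W$.
\end{defn}

For example, $W=Y=X$, $\Gamma=0$, and any K\"ahler class $\omega$ define such a structure. By (2) and (3), both $f_*\mathcal O_Y(-\lfloor\Gamma\rfloor)$ and $f_*\mathcal O_Y$ agree with $\mathcal O_W$ on a dense Zariski open set. In particular, the general fiber of $f$ is connected.

\begin{lem}\label{lem-blowup}
In Definition \ref{def-structure}, let $p:Y'\to Y$ be a composition of blow-ups with smooth centers such that $\Sigma=\Exc(p)\cup p^{-1}(\Supp\Gamma)$ is a simple normal crossing divisor. Then there is a $\mathbb Q$-divisor $\Gamma'$ supported on $\Sigma$, with $p_*\Gamma'=\Gamma$, such that $(W,\omega,f\circ p:(Y',\Gamma')\to W)$ is a quasi-log structure along $V$.
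\end{lem}

\begin{proof}
Put $\Gamma'=p^*\Gamma-K_{Y'/Y}+\delta G$, where $G$ is as in \ref{say-positive} (ii) and $\delta>0$ is small and rational. Then (1) holds. The pair $(Y,\Gamma)$ is sub klt over a general point of $V$, so (2) holds for small $\delta$. Finally, $p_*\mathcal O_{Y'}(-\lfloor\Gamma'\rfloor)\subset\mathcal O_Y(-\lfloor\Gamma\rfloor)$ gives (3).
\end{proof}

The next lemma lowers the dimension of $W$. It combines adjunction with the operation of adding an effective divisor to a quasi-log structure, whose algebraic form is \cite[Lemma 4.6]{fujino}.

\begin{lem}\label{lem-cut}
Let $(W,\omega,f:(Y,\Gamma)\to W)$ be a quasi-log structure along $V$. Let $a\in H^{1,1}(X,\mathbb R)$ and let $F$ be an effective $\mathbb R$-divisor on $Y$. Assume that
\begin{itemize}
\item[(i)] $\Supp\Gamma\cup\Supp F$ is a simple normal crossing divisor;
\item[(ii)] $f^*a-F$ is semipositive;
\item[(iii)] no component of $F$ dominates $W$, and some component $P$ of $F$ satisfies $f(P)\supset V$.
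\end{itemize}
Then there is a quasi-log structure along $V$ with subvariety $W'\subsetneq W$ and class $\omega+ta$, where
\[
0<t\leq\frac{1-\mult_P\Gamma}{\mult_PF}.
\]
\end{lem}

\begin{proof}
Let $t$ be the minimum of $(1-\mult_{E}\Gamma)/\mult_{E}F$ over the components $E$ of $F$ with $f(E)\supset V$. Fix a component $E$ attaining it. The class
\[
f^*(K_X+\omega+ta)-(K_Y+\Gamma+tF)
\]
is positive, being the sum of a positive and a semipositive class.

Positivity is open. We can therefore choose a $\mathbb Q$-divisor $\Theta\geq\Gamma$, close to $\Gamma+tF$ and supported on $\Supp\Gamma\cup\Supp F$, such that:
\begin{itemize}
\item $f^*(K_X+\omega+ta)-(K_Y+\Theta)$ is positive;
\item $\mult_E\Theta=1$;
\item every other prime divisor whose image contains $V$ has coefficient less than one in $\Theta$.
\end{itemize}
Put $W'=f(E)$ and $\Gamma_E=(\Theta-E)|_E$. Then $V\subset W'\subsetneq W$. By adjunction, $f|_E:(E,\Gamma_E)\to W'$ satisfies (1) with the class $\omega+ta$. The choice of $\Theta$ gives (2).

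It remains to check (3). By \ref{say-positive} (iii),
\[
-\lfloor\Theta\rfloor-(K_Y+\{\Theta\})=-(K_Y+\Theta)
\]
is $f$-ample. Hence $R^1f_*\mathcal O_Y(-\lfloor\Theta\rfloor)=0$, and the restriction map
\[
f_*\mathcal O_Y(-\lfloor\Theta-E\rfloor)\longrightarrow f_*\mathcal O_E(-\lfloor\Gamma_E\rfloor)
\]
is surjective. Since $\Theta\geq\Gamma$ and $\mult_E\Gamma<1$, we have $\lfloor\Theta-E\rfloor\geq\lfloor\Gamma\rfloor$. So the source is contained in $\mathcal O_W$, and the target is contained in $\mathcal O_{W'}$.
\end{proof}

Once $W$ is Moishezon, a quasi-log structure gives subadjunction.

\begin{lem}\label{lem-subadj}
Let $(W,\omega,f:(Y,\Gamma)\to W)$ be a quasi-log structure along $V$ with $W$ Moishezon. Let $\pi:\widetilde W\to W$ be a resolution. Then there is an effective $\pi$-exceptional $\mathbb Q$-divisor $E$ such that
\[
\pi^*K_X+(\pi^*\omega)^\flat-K_{\widetilde W}+E
\]
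is pseudo-effective.
\end{lem}

\begin{proof}
The manifold $Y$ is K\"ahler and Moishezon, hence projective. By Lemma \ref{lem-blowup}, we may assume that $f=\pi\circ h$ for a morphism $h:Y\to\widetilde W$. Then $h$ has connected fibers and $h_*\mathcal O_Y(-\lfloor\Gamma\rfloor)$ has rank one.

We claim that $b_Q(\Gamma)\geq0$ if $Q$ is not $\pi$-exceptional. Suppose that $b_Q(\Gamma)<0$. Then every prime divisor $P$ with $h(P)=Q$ satisfies
\[
\mult_P\Gamma+\mult_Ph^*Q<1,
\]
and so $\lfloor\mult_P\Gamma\rfloor\leq-\mult_Ph^*Q$. Let $u$ be a local equation of $Q$ at a general point. It follows that $1/u$ is a local section of $h_*\mathcal O_Y(-\lfloor\Gamma\rfloor)$. Over a general point of $\pi(Q)$, the map $\pi$ is the normalization. Extending $1/u$ by zero on the other local branches, we contradict (3). This proves the claim.

Let $E$ be the negative part of $\sum_Qb_Q(\Gamma)Q$. It is $\pi$-exceptional by the claim. Take a $\mathbb Q$-divisor $H$ on $\widetilde W$ with $H-(\pi^*\omega)^\flat$ ample. By (1), the $\mathbb Q$-divisor $h^*(\pi^*K_X+H)-(K_Y+\Gamma)$ is ample. Let $A$ be a general effective $\mathbb Q$-divisor with small coefficients in its $\mathbb Q$-linear equivalence class. Then
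\[
K_Y+\Gamma+A\sim_{\mathbb Q}h^*(\pi^*K_X+H),\qquad \lfloor\Gamma+A\rfloor=\lfloor\Gamma\rfloor ,
\]
and $b_Q(\Gamma+A)\geq b_Q(\Gamma)$ for all $Q$. By \ref{say-cbf}, the divisor $\pi^*K_X+H-K_{\widetilde W}+E$ is pseudo-effective. Now let $H$ tend to $(\pi^*\omega)^\flat$.
\end{proof}

\section{Maximal Moishezon subvarieties}\label{sec5}

Let $X$ be a compact K\"ahler manifold and let $V\subset X$ be a Moishezon subvariety of dimension $v\geq1$. We obtain a resolution $\mu:\widetilde V\to V$ by normalizing and then blowing up over the singular locus. There is then an effective $\mu$-exceptional divisor $G$ such that $-G$ is $\mu$-ample.

Fix a very ample divisor $H$ on $\widetilde V$. Let $C_0\subset V$ be the image of a general intersection of $v-1$ members of $|H|$. Thus
\[
a\cdot C_0=\mu^*a\cdot H^{v-1}
\]
for all $a\in H^2(X,\mathbb R)$. If $V$ is a curve, then $C_0=V$.

\begin{thm}\label{thm-structure}
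For every $\varepsilon>0$, there is a quasi-log structure $(W,\omega,f:(Y,\Gamma)\to W)$ along $V$ such that $W$ is Moishezon, $\omega$ is K\"ahler, and $\omega\cdot C_0<\varepsilon$.
\end{thm}

\begin{proof}
There are quasi-log structures along $V$ with $\omega$ K\"ahler and $\omega\cdot C_0<\varepsilon$, for instance with $W=X$. Choose one for which $k=\dim W$ is minimal. Suppose that $W$ is not Moishezon. Then $W\neq V$ and $k\geq2$.

\setcounter{step}{0}
\begin{step}[Choice of classes]
Blow up $V$ in $W$ and take a log resolution. We obtain a resolution $\pi:\widetilde W\to W$ and a smooth prime divisor $S\subset\widetilde W$ with $\pi(S)=V$.

By Theorem \ref{thm-volume}, there are K\"ahler classes $\omega_j$ on $X$ such that
\[
\omega_j\cdot C_0=1\quad\text{and}\quad \omega_j^k\cdot W\to\infty .
\]
The classes $\mu^*\omega_j$ are nef and have degree one with respect to $H^{v-1}$. Hence they are bounded in $H^{1,1}(\widetilde V,\mathbb R)$. Some smooth modification $S'$ of $S$ maps to $\widetilde V$ over $V$, and $H^2(S,\mathbb R)\to H^2(S',\mathbb R)$ is injective. So the classes $(\pi^*\omega_j)|_S$ are bounded as well.
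\end{step}

\begin{step}[Singularities along $S$]
Fix $x\in S$. By \ref{say-currents}, there are closed positive currents $T_j\in\pi^*\omega_j$ with analytic singularities such that $\nu(T_j,x)\to\infty$. Let $s_j$ be the generic Lelong number of $T_j$ along $S$. We claim that $s_j\to\infty$.

The current $T_j-s_j[S]$ is positive. Since its singularities are analytic, its local potentials are not identically $-\infty$ on $S$. It therefore restricts to a closed positive current $R_j$ on $S$. The class of $R_j$ is $(\pi^*\omega_j-s_jS)|_S$, and
\[
\nu(R_j,x)\geq\nu(T_j,x)-s_j .
\]
If $s_j$ were bounded along a subsequence, these classes would be bounded and these Lelong numbers unbounded. This is impossible, which proves the claim.
\end{step}

\begin{step}[Cutting down]
By Lemma \ref{lem-blowup}, we may assume that $f=\pi\circ h$ for a morphism $h:Y\to\widetilde W$. Choose a prime divisor $P\subset Y$ with $h(P)=S$. Then $f(P)=V$. The number $\gamma=\mult_P\Gamma<1$ does not depend on $j$.

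For each $j$, choose blow-ups $p_j:Y_j\to Y$ that resolve the singularities of $h^*T_j$ together with $\Gamma$. Let $F_j$ be the divisorial part of $p_j^*h^*T_j$. Then $p_j^*f^*\omega_j-F_j$ is nef, and no component of $F_j$ dominates $W$. The strict transform of $P$ has coefficient at least $s_j$ in $F_j$.

For large $j$, Lemmas \ref{lem-blowup} and \ref{lem-cut} give a quasi-log structure along $V$ with subvariety $W_j\subsetneq W$ and K\"ahler class $\omega+t_j\omega_j$, where
\[
0<t_j\leq\frac{1-\gamma}{s_j}.
\]
Since $t_j\to0$, we have $(\omega+t_j\omega_j)\cdot C_0<\varepsilon$ for large $j$.
\end{step}
This contradicts the minimality of $\dim W$.
\end{proof}

If $V$ is maximal, then necessarily $W=V$ in Theorem \ref{thm-structure}.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $\zeta=\mu^*K_X-K_{\widetilde V}$. Choose a multiple $E$ of $G$ such that $-(\zeta+\delta H+E)$ is $\mu$-nef for all $0\leq\delta\leq1$.

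Fix $0<\delta\leq1$, and apply Theorem \ref{thm-structure}. The class $(\mu^*\omega)^\flat$ is nef and has degree less than $\varepsilon$ with respect to $H^{v-1}$. So $\delta H-(\mu^*\omega)^\flat$ is ample if $\varepsilon$ is small enough. By Lemma \ref{lem-subadj}, there is an effective $\mu$-exceptional $\mathbb Q$-divisor $E_\delta$ such that $\zeta+\delta H+E_\delta$ is big. Let $D$ be an effective $\mathbb R$-divisor in this numerical class. Then
\[
D-E_\delta+E\equiv\zeta+\delta H+E .
\]
The left-hand side is effective, by the negativity lemma over the normalization of $V$. Letting $\delta\to0$, we conclude that $\zeta+E$ is pseudo-effective.
\end{proof}

For curves, Kawamata--Viehweg vanishing can replace the canonical bundle formula.

\begin{proof}[Proof of Theorem \ref{thm-curve}]
We first check that $C$ is a maximal Moishezon subvariety. Suppose that $C\subsetneq W$ with $W$ Moishezon. A resolution of $W$ is projective and contains a curve dominating $C$. A general surface through this curve maps onto a Moishezon surface containing $C$, contrary to the assumption.

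Theorem \ref{thm-structure} now gives a quasi-log structure $(C,\omega,f:(Y,\Gamma)\to C)$ with $\omega\cdot C<1$. The manifold $Y$ is projective, and $f$ factors through a morphism $h:Y\to\widetilde C$. By (2) and (3), the sheaf
\[
\mathcal I=h_*\mathcal O_Y(-\lfloor\Gamma\rfloor)
\]
is a nonzero ideal of $\mathcal O_{\widetilde C}$ whose direct image lies in $\mathcal O_C$. Thus it is contained in the conductor ideal, and $\deg\mathcal I\leq-\deg\mathfrak c$.

Let $M$ be any line bundle of degree $K_X\cdot C+1$ on $\widetilde C$. By (1), $h^*M-(K_Y+\Gamma)$ is ample. Hence
\[
H^1(\widetilde C,M\otimes\mathcal I)\subset H^1\bigl(Y,h^*M\otimes\mathcal O_Y(-\lfloor\Gamma\rfloor)\bigr)=0 .
\]
So every line bundle of degree $K_X\cdot C+1+\deg\mathcal I$ on $\widetilde C$ is nonspecial. Special line bundles exist in every degree at most $2g-2$. Therefore
\[
K_X\cdot C+1-\deg\mathfrak c\geq2g-1 .
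\]
If $C$ is Gorenstein, then $2g-2+\deg\mathfrak c=2p_a(C)-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-normal}]
If $V$ were maximal, pushing forward the divisor in Theorem \ref{thm-main} would show that $K_X|_V-K_V=-\det N_{V/X}$ is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-kappa}]
Let $V$ be a maximal Moishezon subvariety. We may assume that $v=\dim V\geq1$. Let $\omega$ be a K\"ahler class on $X$ and let $D\in|mK_{\widetilde V}|$ with $m>0$. Theorem \ref{thm-main} gives
\[
D\cdot(\mu^*\omega)^{v-1}\leq m\,(K_X\cdot\omega^{v-1}\cdot V)\leq0 .
\]
Hence $D$ is $\mu$-exceptional. There are only finitely many $\mu$-exceptional prime divisors, so $h^0(\widetilde V,mK_{\widetilde V})\leq1$.
\end{proof}

\section{Rational curves}\label{sec6}

We continue to cut down inside the Moishezon subvariety of Theorem \ref{thm-structure}, now using the adjoint class itself. In the projective case, this is the method of Takayama \cite{takayama}.

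\begin{proof}[Proof of Theorem \ref{thm-mori}]
By Theorem \ref{thm-structure}, there is a quasi-log structure $(W,\omega,f:(Y,\Gamma)\to W)$ along $C$ such that
\[
W\text{ is Moishezon}\quad\text{and}\quad (K_X+\omega)\cdot C<0 .
\]
Choose a structure with these two properties for which $\dim W$ is minimal. We no longer require $\omega$ to be K\"ahler. Suppose that $W$ is not uniruled.

\setcounter{step}{0}
\begin{step}
Let $\pi:\widetilde W\to W$ be a resolution. Then $K_{\widetilde W}$ is pseudo-effective by \cite{bdpp}. Choose a small K\"ahler class $\omega_0$ on $X$ such that $a=K_X+\omega+\omega_0$ satisfies $a\cdot C<0$.

On a modification of $\widetilde W$, the big class $\pi^*\omega_0$ becomes the sum of a K\"ahler class and an effective $\mathbb R$-divisor. Thus $(\pi^*\omega_0)^\flat$ is big. By Lemma \ref{lem-subadj}, $(\pi^*a)^\flat+E$ is big for some effective $\pi$-exceptional $\mathbb Q$-divisor $E$. Let $D$ be an effective $\mathbb R$-divisor in this class. Then $D-E$ is $\pi$-numerically trivial, so it is effective by the negativity lemma.
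\end{step}

\begin{step}
By Lemma \ref{lem-blowup}, we may assume that $f$ factors through $\widetilde W$, and that the pull-back $F$ of $D-E$ to $Y$ has simple normal crossing support together with $\Gamma$. The class $f^*a-F$ has degree zero on every curve, so it is semipositive. No component of $F$ dominates $W$.

Since $Y$ is projective, there is a curve $C'\subset Y$ with $f(C')=C$. We have $F\cdot C'=f^*a\cdot C'<0$. Hence some component of $F$ contains $C'$. Lemma \ref{lem-cut} gives a quasi-log structure along $C$ with subvariety $W'\subsetneq W$ and class $\omega+ta$, where $t>0$. The subvariety $W'$ is Moishezon, and $(K_X+\omega+ta)\cdot C<0$. This contradicts the choice of $W$.
\end{step}

Thus $W$ is uniruled. Take a covering family of rational curves on $\widetilde W$. By specialization, every point of $\widetilde W$ lies on a connected union of rational curves of positive degree with respect to $\pi^*\omega_0$. The image of this union is connected and is not a point. So a rational curve passes through every point of $W$.
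\end{proof}

\section{K\"ahler classes of large volume}\label{sec7}

It remains to prove the following theorem. For projectivity criteria in terms of the dual K\"ahler cone, which concern the case $W=X$, compare \cite{op} and \cite{lin}.

\begin{thm}\label{thm-volume}
Let $X$ be a compact K\"ahler manifold and let $C\subset X$ be a curve. Let $\mathcal K$ be the set of K\"ahler classes $\omega$ on $X$ with $\omega\cdot C=1$. If a subvariety $W\subset X$ of dimension $k$ is not Moishezon, then $\omega^k\cdot W$ is unbounded on $\mathcal K$.
\end{thm}

\begin{proof}
Assume that $\omega^k\cdot W\leq R$ for all $\omega\in\mathcal K$. We show that $W$ is Moishezon. We may assume that $k\geq2$. Let $\pi:\widetilde W\to W\subset X$ be a resolution.

\setcounter{step}{0}
\begin{step}[A Lie algebra]
Let $\mathfrak g$ be the $\mathbb Q$-Lie algebra of pairs $(D,D')$ with the following properties:
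\begin{itemize}
\item $D$ and $D'$ are degree-preserving derivations of the rings $H^*(X,\mathbb Q)$ and $H^*(\widetilde W,\mathbb Q)$, respectively;
\item $\pi^*\circ D=D'\circ\pi^*$;
\item $D$ and $D'$ annihilate all rational classes of type $(p,p)$, for every $p$.
\end{itemize}
We use the same letter $D$ for both members of a pair. These conditions are linear over $\mathbb Q$. So $\mathfrak g_{\mathbb C}$ contains the derivation $\theta$ that acts on $H^{p,q}$ as multiplication by $p-q$. Decomposing under $\operatorname{ad}\theta$, we get
\[
\mathfrak g_{\mathbb C}=\bigoplus_{r\in\mathbb Z}\mathfrak g^r,\qquad \mathfrak g^r(H^{p,q})\subset H^{p+r,q-r},\qquad\overline{\mathfrak g^r}=\mathfrak g^{-r}.
\]

The class of a subvariety $Z\subset X$ and the class of a point are Hodge classes. Hence
\begin{equation}\label{eq-integral}
\int_ZDb=\int_XD(b\cup[Z])=0
\end{equation}
for all $D\in\mathfrak g_{\mathbb C}$ and $b\in H^{2\dim Z}(X,\mathbb C)$. Likewise, $\int_{\widetilde W}Db=0$ for $b\in H^{2k}(\widetilde W,\mathbb C)$.
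\end{step}

\begin{step}[Flows preserving $\mathcal K$]
Let $D\in\mathfrak g^0$ be real. By \eqref{eq-integral}, $e^{tD}$ preserves all the numbers $\omega^{\dim Z}\cdot Z$. So it preserves $\mathcal K$ for every $t\in\mathbb R$, by \ref{say-dp} (i).

Next let $D\in\mathfrak g^1$. The operator
\[
T=-\tfrac12(D\overline D+\overline DD)
\]
preserves $H^{1,1}(X,\mathbb R)$. For $\omega\in\mathcal K$, put $\omega_t=e^{tT}\omega$ and $\sigma_t=D\omega_t\in H^{2,0}(X)$. Then $\overline D\omega_t=\overline{\sigma_t}$, and the Leibniz rule gives
\[
T(\omega_t^m)=m\,\omega_t^{m-1}\,T\omega_t-m(m-1)\,\omega_t^{m-2}\sigma_t\overline{\sigma_t}.
\]
Integrating over a subvariety $Z$ of dimension $m$ and using \eqref{eq-integral}, we obtain
\begin{equation}\label{eq-flow}
\frac{d}{dt}\int_Z\omega_t^m=m(m-1)\int_Z\omega_t^{m-2}\sigma_t\overline{\sigma_t},
\end{equation}
where the right-hand side is zero for $m=1$.

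The class $\sigma_t$ is represented by a holomorphic two-form. So the right-hand side of \eqref{eq-flow} is nonnegative as long as $\omega_t$ is K\"ahler. If $\omega_t$ is K\"ahler on $[0,t_0)$, it follows that $\int_Z\omega_{t_0}^m\geq\int_Z\omega^m>0$ for all $Z$. Then $\omega_{t_0}$ is K\"ahler by \ref{say-dp} (i). Since degrees on curves are constant, $e^{tT}\mathcal K\subset\mathcal K$ for all $t\geq0$.
\end{step}

\begin{step}[Compactness]
Let $\mathcal P$ be the closure of $\pi^*\mathcal K$ in $H^{1,1}(\widetilde W,\mathbb R)$. It is a convex set of nef classes, on which $\alpha^k\leq R$. It is stable under both kinds of flows.

We record an elementary inequality. Let $\alpha$ be nef, let $\eta$ be K\"ahler, and assume that $\alpha-\eta$ is pseudo-effective. Let $\Omega$ be either a nef class or a class $\sigma\overline\sigma$ with $\sigma\in H^{2,0}(\widetilde W)$. Put $r=k-1$ in the first case and $r=k-2$ in the second. Expanding $\alpha^r-\eta^r=(\alpha-\eta)\sum_i\alpha^i\eta^{r-1-i}$, we find
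\begin{equation}\label{eq-compare}
\alpha^r\cdot\Omega\geq\eta^r\cdot\Omega .
\end{equation}

Fix $\alpha_0\in\pi^*\mathcal K$. By \ref{say-dp} (ii), there is a K\"ahler class $\eta$ with $\alpha_0-\eta$ pseudo-effective. For $\alpha\in\mathcal P$, convexity and \eqref{eq-compare} give
\[
k\,\alpha\cdot\eta^{k-1}\leq k\,\alpha\cdot\alpha_0^{k-1}\leq(\alpha+\alpha_0)^k\leq2^kR .
\]
Hence $\mathcal P$ is compact.
\end{step}

\begin{step}[An invariant class]
Let $\mathcal M\subset\mathcal P$ be the set on which the top self-intersection attains its maximum. This maximum is positive. The set $\mathcal M$ is compact, and it is convex by the concavity in \ref{say-dp}. Let $\alpha\in\mathcal M$ be its barycenter with respect to Lebesgue measure on its affine span. We claim that $\mathfrak g_{\mathbb C}$ annihilates $\alpha$.

If $D\in\mathfrak g^0$ is real, the linear automorphisms $e^{tD}$ preserve $\mathcal M$ and so fix $\alpha$. Thus $\mathfrak g^0\alpha=0$.

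Let $D\in\mathfrak g^1$ and put $\sigma=D\alpha$. Formula \eqref{eq-flow} also holds on $\widetilde W$, and $e^{tT}\alpha\in\mathcal P$ for $t\geq0$. By maximality, $\alpha^{k-2}\cdot\sigma\overline\sigma\leq0$. Since $\alpha$ is nef and big, \eqref{eq-compare} forces $\sigma=0$. Thus $\mathfrak g^1\alpha=0$, and $\mathfrak g^{-1}\alpha=0$ by conjugation.

Finally, $\mathfrak g^r\alpha\subset H^{1+r,1-r}=0$ for $|r|\geq2$. This proves the claim.
\end{step}

Since $\mathfrak g$ is defined over $\mathbb Q$, the class $\alpha$ is a real linear combination of rational classes annihilated by $\mathfrak g$. These are annihilated by $\theta$, so they have type $(1,1)$. Bigness is an open condition, and therefore $\widetilde W$ has a big rational class. Hence $W$ is Moishezon.
\end{proof}

\end{document}
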